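\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\intr}{\operatorname{int}}

\title[The linear conjecture]{Harnack-type inequalities and the linear conjecture for non-monotone renewal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The linear conjecture of van den Bosch, Metz and Diekmann states that a population spreads at the speed of its linearization if crowding never increases reproduction and has no effect at a large distance. We prove it for multi-type renewal equations on $\R^N$, under a nondegeneracy condition that cannot be omitted. The feedback may be nonlocal, delayed and non-monotone. The main tool is a space-time Harnack-type inequality for the $\ell^1$-norm of the solution. For bounded positive solutions with exponentially localized interactions, we also locate the front up to a bounded error, in all directions at once. The logarithmic delay is the same for every such feedback.
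\end{abstract}

\maketitle

\section{Introduction}

A Harnack inequality turns smallness of a positive solution at one point into smallness on a whole region, where a nonlinear problem can then be replaced by its linearization. For systems with nonlocal dispersal, such estimates are hard to obtain component by component. Chen and Wu \cite{CW} recently observed that this is unnecessary for traveling waves. The $\ell^1$-norm of a wave profile obeys a Harnack inequality whatever the coupling is, and they used this to show that the minimal wave speed of a non-cooperative epidemic system is the linear one.

Their inequality concerns functions of one variable. We show that the same principle determines the speed of time-dependent solutions in the general renewal model of spatial population dynamics,
\begin{equation}\label{model}
u_i(X)=f_i(X)+\sum_{j=1}^n\int\theta_{ij}(X;Y)\,u_j(X-Y)\,B_{ij}(dY),\qquad i=1,\dots,n.
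\end{equation}
Here $X=(t,x)\in\R\times\R^N$, and $Y=(a,\xi)\in(0,\infty)\times\R^N$ is a pair of age and displacement. The unknown $u_i$ is the birth rate of type $i$, and $f\ge0$ is the contribution of the founders. The nonnegative measure $B_{ij}$ describes the offspring of type $i$ that a parent of type $j$ produces in an empty habitat. The factor $\theta_{ij}\ge0$ is the effect of the population on its own reproduction. It may depend on $u$ in any way, and we regard it as a given Borel function along the solution.

Throughout, $u$ and $f$ are nonnegative Borel functions that vanish for $t<0$, the function $u$ is bounded on $\{t\le T\}$ for each $T$, and $\theta_{ij}(X;Y)=1$ if $a>t$. We measure the population by one of the two quantities
\begin{equation}\label{defU}
U(t,x)=|u(t,x)|_1\qquad\text{or}\qquad U(t,x)=\int_{-\infty}^t|u(t',x)|_1\,dt'.
\end{equation}
The first suits a habitat that recovers. The second, called the cumulative case, suits permanent effects such as lifelong immunity. Our basic assumption is the following.
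\begin{enumerate}
\item[(F0)] There are a matrix $B^0$ of nonnegative measures, an integer $\ell_0\ge1$ and a lower semicontinuous function $k\ge0$, $k\not\equiv0$, on $(0,\infty)\times\R^N$ such that, for all $X,i,j$,
\[
\theta_{ij}(X;\cdot)B_{ij}\ge B^0_{ij},\qquad \sum_{i'=1}^n\big((B^0)^{*\ell_0}\big)_{i'j}\ge k(Y)\,dY .
\]
\end{enumerate}
Thus crowding cannot stop all dispersing offspring. Let $\cV$ be the convex hull of the open set $\{\xi/a: k(a,\xi)>0\}$, and let $Q_b(X)$ be the open ball of radius $b$ about $X$ in $\R^{1+N}$.

\begin{theorem}[Space-time $\ell^1$-norm Harnack-type inequality]\label{thm:H}
Assume {\rm(F0)} and let $V\subset\cV$ be compact. There is $H\ge1$, depending only on $k$ and $V$, such that both functions in \eqref{defU} satisfy
\[
\inf_{Q_b(X+T(1,v))}U\ \ge\ e^{-HT}\int_{Q_b(X)}U
\]
for all $X\in\R^{1+N}$, $v\in V$, $b\ge1$ and $T\ge Hb$.
\end{theorem}

Only column sums enter (F0). In particular $B^0$ may be diagonal, so the feedback may switch off the coupling between types completely. No condition on the tails of $B$ is needed.

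We apply Theorem \ref{thm:H} to the \emph{linear conjecture}, formulated by van den Bosch, Metz and Diekmann \cite{BMD} and discussed by Mollison \cite{Mo}. It states that a nonlinear model has the same velocity of expansion as its linearization, provided that (i) reproduction in an occupied habitat never exceeds reproduction in an empty one, and (ii) an individual has a negligible influence on the habitat far from its position. The conjecture was stated in words. For \eqref{model} we express the two conditions as follows.
\begin{enumerate}
\item[(F1)] $\theta_{ij}\le1$ for all $i,j$.
\item[(F2)] For all $R,\eps>0$ there are $L,\delta>0$ such that, for every $X$,
\[
\int_{Q_L(X)}U\le\delta\quad\Longrightarrow\quad\int_{Q_R(X)}\Theta_R\le\eps,
\]
where $\Theta_R(X):=\sum_{i,j}\int_{|Y|\le R}(1-\theta_{ij}(X;Y))\,B_{ij}(dY)$.
\end{enumerate}
Condition (F1) excludes an Allee effect at every age and displacement. Condition (F2) says that little reproduction is lost, on average, where the nearby population is small. For example, in the epidemic model of Diekmann \cite{Di}, $\theta$ is the fraction of remaining susceptibles, and $1-\theta$ is a multiple of the cumulative $U$.

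The conjecture is known for order-preserving models \cite{Di,We,Lui,WLL} and for models lying between two order-preserving ones \cite{Th,Wa}. Beyond these, proofs have been given for particular structures: the Fisher--KPP equation with nonlocal competition \cite{HR}, non-cooperative KPP systems \cite{Gi}, and predator--prey systems \cite{DGM}. These three works use parabolic regularity, which \eqref{model} does not have. For instance, the propagation results of \cite{FKT} for nonlocal dispersal with nonlocal competition assume a pointwise inequality between the two kernels, which restores the comparison principle. See \cite{VX} for recent work on periodic nonlocal KPP systems. To our knowledge, the conjecture has not been proved for a general feedback.

A finer prediction, due to Ebert and van Saarloos \cite{ES}, is that such fronts have a universal logarithmic delay. For the Fisher--KPP equation this is due to Bramson \cite{Br} on the line and to G\"artner \cite{Ga} in $\R^N$. Extensions cover periodic media \cite{HNRR,Sh}, scalar nonlocal dispersal \cite{Gr}, nonlocal competition with local diffusion on the line \cite{Pe,BHR}, and data close to a spectrally stable front \cite{AS}. See also the preprints \cite{P1,P2} on nonlocal Fisher--KPP equations. We obtain the delay for \eqref{model} in every dimension, with no symmetry and no assumption on the dynamics behind the front beyond boundedness.

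\subsection{Notations}
\begin{enumerate}[1.]
\item $|\cdot|_1$ is the $\ell^1$-norm, $|\cdot|$ the Euclidean norm, and $[n]=\{1,\dots,n\}$. Inequalities between vectors are componentwise, and $e$ denotes a unit vector of $\R^N$.
\item $\widehat B(s,\lambda):=\int e^{-sa+\lambda\cdot\xi}B(dY)$ for $(s,\lambda)\in\R\times\R^N$. Its spectral radius is $\rho(s,\lambda)$, with $\rho=\infty$ if an entry is infinite.
\item $\Lambda_1(P)$ is the spectral bound of a matrix $P$.
\item $m(X):=\int_{Q_1(X)}U$ and $r:=(N+2)/2$.
\item $c$ and $C$ are positive constants that may change from line to line.
\end{enumerate}

\subsection{Spreading speed and position of the front}
We always make the following assumptions on the linear part.
\begin{enumerate}
\item[(B1)] $\widehat B(s,0)$ is finite for some $s$, the matrix $\widehat B(s,0)$ is irreducible, and $\rho(0,0)>1$.
\item[(B2)] $f$ is not a.e.\ zero, and $\sup e^{-st+\lambda\cdot x}|f(t,x)|_1<\infty$ whenever $\widehat B(s,\lambda)$ is finite.
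\end{enumerate}
Condition (B2) holds if the founders form a bounded, compactly supported population. The linear speeds and the linear spreading set are
\begin{equation}\label{cstar}
\begin{gathered}
c^*(e):=\inf\{s/l:\ l>0,\ \rho(s,le)\le1\},\\
W:=\{v\in\R^N:\ v\cdot e\le c^*(e)\text{ for all }e\}.
\end{gathered}
\end{equation}
We allow $c^*(e)=\infty$.

\begin{theorem}[The linear conjecture]\label{thm:speed}
Assume {\rm(F0)--(F2)} and $\intr W\subset\cV$.
\begin{enumerate}[(a)]
\item If $c>c^*(e)$, then $\sup_{x\cdot e\ge ct}|u(t,x)|_1\to0$ as $t\to\infty$.
\item If $V\subset\intr W$ is compact, then $\liminf_{t\to\infty}\inf_{v\in V}U(t,tv)>0$.
\end{enumerate}
\end{theorem}

The inclusion $\intr W\subset\cV$ is automatic if $k>0$ on a set $(0,\delta)\times\{|\xi|<\delta\}$, because then $\cV=\R^N$. Condition (F0) is not part of the original conjecture, but it cannot be omitted.

\begin{remark}
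Let $n=N=1$, let $B$ be twice the Lebesgue measure on $(1,2)\times(-\frac12,\frac12)$, and let $f=4$ on $[0,\frac12]\times[-\frac12,\frac12]$ and $f=0$ elsewhere. For $a\le t$, put $\theta=0$ if the integral of $u$ over $[t-3,t]\times[x-2,x+2]$ exceeds $1$, and $\theta=1$ otherwise. Then (F1) and (F2) hold, but $u=f$ solves \eqref{model}. The population dies out.
\end{remark}

To locate the front we need quantitative hypotheses.
\begin{enumerate}
\item[(A1)] For each $e$, the infimum in \eqref{cstar} is attained at a point $(s(e),\lambda(e))$, with $\lambda(e)\in(0,\infty)e$, near which $\widehat B$ is finite. In the cumulative case, also $c^*(e)>0$.
\item[(A2)] $u$ is bounded. For some $\delta>0$, each $u_i$ is bounded away from zero on compact subsets of $\{t\ge1/\delta,\ \operatorname{dist}(x,tW)\le\delta t\}$.
\item[(A3)] There are $C,\kappa,\gamma>0$ such that
\[
1-\theta_{ij}(X;Y)\le Ce^{C|Y|}E(X)^\gamma,\qquad E(X):=\sup_{Y'\in[0,\infty)\times\R^N}e^{-\kappa|Y'|}U(X-Y').
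\]
\end{enumerate}
By Lemma \ref{lem:disp} below, the point in (A1) is unique and depends smoothly on $e$. Define
\[
Z(t,x):=\max_{|e|=1}\big(\lambda(e)\cdot x-s(e)t\big)+\frac{N+2}{2}\log(1+t).
\]

\begin{theorem}\label{thm:front}
Assume the hypotheses of Theorem \ref{thm:speed} and {\rm(A1)--(A3)}. There is $C>0$ such that the following hold.
\begin{enumerate}[(a)]
\item $|u|_1\le CZe^{-Z}$ wherever $Z\ge1$.
\item $u_i\ge C^{-1}Ze^{-Z}$ for each $i\in[n]$, wherever $C\le Z\le\sqrt t$.
\item For every $Z_0\in\R$, $\ \liminf_{t\to\infty}\inf\{U(t,x):Z(t,x)\le Z_0\}>0$.
\end{enumerate}
\end{theorem}

Thus the front stays within a bounded distance of the surface $\{Z=0\}$, which depends only on $B$. For $N=1$ the right front is at $c^*t-\frac{3}{2\lambda}\log t+O(1)$. Some condition like (A3) is necessary, since slowly decaying competition causes an algebraic delay \cite{Pe,BHR}. We do not claim convergence to a wave, and (F0) excludes lattices and discrete time.

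The theorems apply to differential systems of the form
\begin{equation}\label{system}
\partial_tu_i=D_i\Delta u_i+d_i(J_i*u_i-u_i)+\sum_{j=1}^n\big(P_{ij}-\mu_{ij}(t,x)\big)u_j .
\end{equation}
Here $D_i,d_i\ge0$ and $J_i$ is a probability density. For each $i$, either $D_i>0$, or $d_i>0$ and $J_i$ is continuous and positive at $0$. The matrix $P$ is essentially nonnegative and irreducible, with $\Lambda_1(P)>0$.

\begin{corollary}\label{cor}
Let $u\ge0$ be a bounded continuous mild solution of \eqref{system} with nonzero compactly supported initial data. Suppose that the $\mu_{ij}$ are continuous and that $0\le\mu_{ij}\le\nu*|u|_1$ for a finite measure $\nu$ on $[0,\infty)\times\R^N$. For $i\ne j$, suppose that $\mu_{ij}<P_{ij}$ or $\mu_{ij}\equiv P_{ij}=0$. Then the conclusions of Theorem \ref{thm:speed} hold with $U=|u|_1$ and
\[
c^*(e)=\inf_{l>0}\frac1l\,\Lambda_1\Big(P+\operatorname{diag}\Big(D_il^2+d_i\int J_i(\xi)(e^{le\cdot\xi}-1)\,d\xi\Big)\Big).
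\]
If the $J_i$ have all exponential moments and $\nu$ has some exponential moment, the conclusions of Theorem \ref{thm:front} hold as well.
\end{corollary}

This covers the equation of \cite{FKT} without the inequality between the kernels, and the Cauchy problem for the network model of \cite{CW}; see Subsection \ref{sec:examples}.

The idea of estimating only the $\ell^1$-norm, and of normalizing by its local size to reach the linear problem, is taken from \cite{CW}. The change of measure in Lemma \ref{lem:ray} is standard for branching random walks \cite{Bi}. Our barriers are modeled on the Dirichlet heat kernel, as in \cite{HNRR}, and the use of the upper bound to control the feedback ahead of the front follows \cite{BHR}.

Section \ref{sec:linear} contains the linear theory and the proof of Theorem \ref{thm:H}. Theorem \ref{thm:speed} is proved in Section \ref{sec:speed}, and Theorem \ref{thm:front} in Section \ref{sec:front}. The barriers and the examples are treated in the Appendix.

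\section{Linear theory and space-time Harnack estimates}\label{sec:linear}

\subsection{Comparison for the linear equation}

\begin{lemma}\label{lem:comp}
Let $G$ be a matrix of nonnegative measures on $(0,\infty)\times\R^N$ that are finite on $\{a\le1\}$. Let $\varphi\ge0$ be bounded on $\{t\le T\}$ and vanish for $t<0$. If $\varphi\le G*\varphi$ on $\{t\le T\}$, then $\varphi=0$ there.
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that the row sums of $G(\{a\le\delta\})$ are at most $1/2$. The supremum of the components of $\varphi$ over $\{t<\delta,\ t\le T\}$ is then at most half of itself, so it is zero. Repeat on consecutive intervals of length $\delta$.
\end{proof}

Assume (F1), let $\rho(s,\lambda)<1$, and let $\psi$ be a right Perron eigenvector of $\widehat B(s,\lambda)$. By (B2), $\bar u=Me^{st-\lambda\cdot x}\psi$ satisfies $\bar u\ge f+B*\bar u$ for large $M$. Lemma \ref{lem:comp}, applied to $(u-\bar u)_+$, gives
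\begin{equation}\label{crude}
|u(t,x)|_1\le Ce^{st-\lambda\cdot x}\qquad\text{if }\rho(s,\lambda)<1.
\end{equation}
The supremum in (B2) is log-convex in $(s,\lambda)$. Hence the constants in (B2) and \eqref{crude} are locally uniform in the interior of $\{\widehat B<\infty\}$.

\subsection{A Harnack-type inequality}

\begin{proof}[Proof of Theorem \ref{thm:H}]
By \eqref{model} and (F0), $u\ge B^0*u$ on $\R^{1+N}$. Iterating $\ell_0$ times and adding the components gives $|u|_1\ge k*|u|_1$. This inequality is preserved by integration in time. So, in both cases of \eqref{defU},
\begin{equation}\label{Uk}
U\ge k^{*\ell}*U\qquad\text{for all }\ell\ge1.
\end{equation}

Since $\{k>0\}$ is open and $V$ is compact, finitely many points $Y_1,\dots,Y_p$ of $\{k>0\}$ generate a convex cone containing $\{1\}\times V$. There are $\beta,\delta>0$ such that $k\ge\beta$ on each $Q_\delta(Y_j)$. We claim that, for some $\beta_1\in(0,1)$ and every sum $S$ of $\ell$ of these points, with repetitions allowed,
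\begin{equation}\label{kl}
k^{*\ell}\ge\beta_1^\ell\quad\text{on }Q_{\ell\delta/2}(S).
\end{equation}
This follows by induction. Indeed, two balls of radii $\ell\delta/2$ and $\delta$ whose centers are less than $(\ell+1)\delta/2$ apart contain a common ball of radius $\delta/4$.

Write $T(1,v)=\sum c_jY_j$ with $c_j\ge0$. The ages of the $Y_j$ are positive, so $\sum c_j$ is comparable to $T$. Put $\ell=\sum\lfloor c_j\rfloor$ and $S=\sum\lfloor c_j\rfloor Y_j$. Then $|S-T(1,v)|\le C$ and $cT-C\le\ell\le CT$. If $H$ is large and $T\ge Hb$, then $Q_{2b}(T(1,v))\subset Q_{\ell\delta/2}(S)$ and $\beta_1^\ell\ge e^{-HT}$. The theorem follows from \eqref{Uk} and \eqref{kl}.
\end{proof}

\subsection{Linear growth along rays}
Let $B_R$ be the restriction of $B$ to $\{|Y|\le R\}$.

\begin{lemma}\label{lem:ray}
Assume {\rm(F0)} and {\rm(F1)}, and let $v\in\cV\cap\intr W$. There are $R,a_0,C_0>0$ and $\rho_0>1$ such that, for every $\delta>0$ and all sufficiently large $\ell$,
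\[
\sum_{i=1}^n(B_R^{*\ell})_{ij}\big(Q_{\delta\ell}(\ell a_0(1,v))\big)\ge\rho_0^\ell e^{-C_0\delta\ell},\qquad j\in[n].
\]
\end{lemma}

\begin{proof}
Let $F_R(\lambda)$ be the spectral radius of $\widehat{B_R}(\lambda\cdot v,\lambda)$. It is continuous in $\lambda$ and increases to $\rho(\lambda\cdot v,\lambda)$ as $R\to\infty$. The limit exceeds $1$. For $\lambda=0$ this is (B1). For $\lambda=le$ with $l>0$, the opposite inequality would give $c^*(e)\le v\cdot e$, contrary to $v\in\intr W$.

Since $v\in\cV$, for each $e$ the function $k$ is positive somewhere in $\{e\cdot(\xi-av)>0\}$. By (F0), monotone convergence and compactness of the sphere, there are $R_0,c>0$ such that, for every $e$, each column of $B_{R_0}^{*\ell_0}$ gives mass at least $c$ to $\{e\cdot(\xi-av)>c\}$. The spectral radius of a nonnegative matrix is at least its smallest column sum, so $F_R(\lambda)^{\ell_0}\ge ce^{c|\lambda|}$ for $R\ge R_0$. The sets $\{F_R\le1\}$ are therefore compact and decreasing, with empty intersection. Fix $R$ so large that this set is empty and $B_R$ is irreducible. Then $F_R$ has a minimum $\rho_0>1$ at some $\lambda$.

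Let $\phi$ be a left Perron eigenvector at this point. The measures
\[
\rho_0^{-1}\phi_i\phi_j^{-1}e^{\lambda\cdot(\xi-av)}(B_R)_{ij}(dY)
\]
define an irreducible Markov chain that moves from $j$ to $i$ with increment $Y$. The identity $\nabla F_R(\lambda)=0$ says that $\xi-av$ has stationary mean zero. Hence the stationary mean of $Y$ is $a_0(1,v)$ for some $a_0>0$. By the law of large numbers, for large $\ell$ the sum of $\ell$ increments lies in $Q_{\delta\ell}(\ell a_0(1,v))$ with probability at least $1/2$, from any initial state. On this ball $|\lambda\cdot(\xi-av)|\le C\delta\ell$. Undoing the change of measure gives the result.
\end{proof}

\subsection{The dispersion relation}\label{sec:disp}
In this subsection we assume (F0), (F1) and (A1). Let $(s,\lambda)$ be an interior point of $\{\widehat B<\infty\}$ with $\rho(s,\lambda)=1$, and let $\psi$ be the normalized right Perron eigenvector. Then
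\[
p_{ij}(dY):=\psi_i^{-1}\psi_j\,e^{-sa+\lambda\cdot\xi}B_{ij}(dY)
\]
defines an irreducible Markov chain that moves from $i$ to $j$ with increment $Y$. The increments have an exponential moment. Let $\E_i$ be the expectation over one step $(j,Y)$ from $i$, and let $\pi$ be the stationary law. Put
\[
\bar a=\sum_i\pi_i\E_i[a],\qquad v=\bar a^{-1}\sum_i\pi_i\E_i[\xi],\qquad \zeta=\xi-av .
\]
Since $\zeta$ has stationary mean zero, there are $\chi_i\in\R^N$ with $\chi_i=\E_i[\chi_j-\zeta]$. Define
\[
\Sigma=\sum_i\pi_i\E_i\big[(\chi_j-\chi_i-\zeta)^{\otimes2}\big].
\]
Near $(s,\lambda)$, the set $\{\rho=1\}$ is the graph of an analytic function $s=\sigma(\lambda)$. The perturbation formulas for a simple eigenvalue give $\nabla\sigma=v$ and $\nabla^2\sigma=\Sigma/\bar a$.

\begin{lemma}\label{lem:disp}
The matrix $\Sigma$ is positive definite. The point $(s(e),\lambda(e))$ is unique, depends smoothly on $e$, and satisfies $\rho=1$. The corresponding $v=v(e)$ belongs to $W$ and satisfies $s(e)=\lambda(e)\cdot v(e)$. Moreover, $\intr W\ne\emptyset$.
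\end{lemma}

\begin{proof}
If $e^\top\Sigma e=0$, then $e\cdot\zeta=e\cdot(\chi_j-\chi_i)$ for $B_{ij}$-a.e.\ $Y$. Then $e\cdot\zeta$ takes finitely many values $B^{*\ell_0}$-almost everywhere, which contradicts (F0).

At a minimizer in (A1) we have $\rho=1$, since otherwise $s$ could be decreased. The derivative of $\sigma(le)/l$ in $l$ vanishes there, which means $\sigma(\lambda)=\lambda\cdot\nabla\sigma(\lambda)$. As $\nabla^2\sigma>0$, the implicit function theorem gives a smooth solution $\lambda\in(0,\infty)e'$ of this equation for all $e'$ near $e$.

The function $\log\rho$ is convex by Kingman's theorem \cite{Ki}, so $\{\rho\le1\}$ is convex. At any of the above solutions, this set lies above the tangent plane of $\sigma$. That is, $s'\ge v\cdot\lambda'$ whenever $\rho(s',\lambda')\le1$. By strict convexity, equality holds only at the point of tangency. Hence $v\in W$, and the solution is the unique minimizer in its direction.

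If $W$ were contained in a hyperplane orthogonal to $e$, then $c^*(e)=v(e)\cdot e=v(-e)\cdot e=-c^*(-e)$. The point $(0,0)$ would be a convex combination of $(s(\pm e),\lambda(\pm e))$, contrary to $\rho(0,0)>1$.
\end{proof}

From now on these objects are taken at $(s(e),\lambda(e))$. By compactness, all constants are uniform in $e$. In particular, $\E_i[e^{\eps_0|Y|}]\le C$ for some $\eps_0>0$. Put
\begin{equation}\label{tilt}
q=x-vt,\qquad u_i=\psi_ie^{-\lambda\cdot q}w_i(t,q),\qquad (\cP w)_i(t,q)=\E_i\big[w_j(t-a,q-\zeta)\big].
\end{equation}
This substitution transforms $B*u$ into $\cP w$.

\begin{lemma}\label{lem:corr}
There are operators $\mathcal T_i=\chi_i\cdot\nabla+\alpha_i\partial_t+\beta_i:\nabla^2$ with constant coefficients and the following property. If $F$ is the sum of a linear function of $t$ and a quadratic polynomial in $q$, and $w_i=F+\mathcal T_iF$, then
\[
w_i-(\cP w)_i=\bar a\,\partial_tF-\tfrac12\Sigma:\nabla^2F .
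\]
\end{lemma}

\begin{proof}
On expanding $w_i-(\cP w)_i$, the coefficient of $\nabla F$ is $\chi_i-\E_i[\chi_j-\zeta]=0$. The coefficients of $\partial_tF$ and $\nabla^2F$ are
\[
\alpha_i-\E_i[\alpha_j]+\E_i[a],\qquad \beta_i-\E_i[\beta_j]-\tfrac12\E_i[\zeta\otimes\zeta-\chi_j\otimes\zeta-\zeta\otimes\chi_j].
\]
Their $\pi$-averages are $\bar a$ and $-\Sigma/2$. By irreducibility, $\alpha$ and $\beta$ can be chosen so that each coefficient equals its average for every $i$.
\end{proof}

\section{Determination of the spreading speed}\label{sec:speed}
In this section the hypotheses of Theorem \ref{thm:speed} are in force.

\subsection{Growth at low density}
We first show that the local mass cannot decrease along a ray while the surrounding population is small.

\begin{lemma}\label{lem:growth}
Let $V\subset\intr W$ be compact, let $H$ be given by Theorem \ref{thm:H}, and let $v_0\in V$. There are $T\ge H$, $L\ge1$ and $\delta_0>0$ such that, for all $X$ and all $|v-v_0|\le1/T$,
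\[
\int_{Q_L(X)}U\le\delta_0\quad\Longrightarrow\quad m(X+T(1,v))\ge m(X).
\]
\end{lemma}

\begin{proof}
Put $m_*(X)=\int_{Q_1(X)}|u|_1$. It suffices to prove the implication with $m_*$ in place of $m$. Indeed, in the cumulative case $U$ is nondecreasing in $t$, so the hypothesis passes from $X$ to $X-(t',0)$ for all $t'\ge0$, and $m(X)=\int_0^\infty m_*(X-(t',0))\,dt'$. We may assume $m_*(X)>0$.

Take $R,a_0,C_0,\rho_0$ from Lemma \ref{lem:ray} for $v_0$. Choose $\delta>0$ with $(C_0+H^2)\delta<\log\rho_0$. Then choose $\ell\ge1/\delta$ so large that the lemma applies and
\begin{equation}\label{ell}
|Q_1|^2e^{-2H^2}\rho_0^\ell e^{-(C_0+H^2)\delta\ell}\ge2 .
\end{equation}
Put $b=\delta\ell+1$, $X_1=X+H(1,v_0)$, $X_2=X_1+\ell a_0(1,v_0)$ and $X_3=X_2+Hb(1,v_0)$.

{\bf Step 1}. {\it Normalization.}
Let $\hat u=e^{H^2}u/m_*(X)$. By Theorem \ref{thm:H}, $|\hat u|_1\ge1$ on $Q_1(X_1)$. Define $\varphi=\hat u/|\hat u|_1$ on this ball and $\varphi=0$ elsewhere. Then $0\le\varphi\le\hat u$, and $|\varphi|_1=1$ on $Q_1(X_1)$.

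{\bf Step 2}. {\it Comparison with the linear evolution.}
Let $\mathcal B$ be convolution with $B_R$, and let $\mathcal B_\theta$ be the same operator with the factors $\theta_{ij}$ inserted. Both are bounded on $L^1$ and on $L^\infty$. By \eqref{model}, $\hat u\ge\mathcal B_\theta^\ell\varphi$. From
\[
\mathcal B^\ell-\mathcal B_\theta^\ell=\sum_{j=1}^\ell\mathcal B_\theta^{\ell-j}(\mathcal B-\mathcal B_\theta)\mathcal B^{j-1}
\]
and the boundedness of $\varphi$, we obtain
\[
\|\mathcal B^\ell\varphi-\mathcal B_\theta^\ell\varphi\|_{L^1}\le C_\ell\int_{Q_{1+\ell R}(X_1)}\Theta_R ,
\]
where $C_\ell$ does not depend on $X$. By Lemma \ref{lem:ray},
\[
\int_{Q_b(X_2)}|\mathcal B^\ell\varphi|_1\ge|Q_1|\rho_0^\ell e^{-C_0\delta\ell}.
\]
By (F2), we can choose $L$ and $\delta_0$ so that the error is at most half of the last quantity. Hence $\int_{Q_b(X_2)}|\hat u|_1\ge\frac12|Q_1|\rho_0^\ell e^{-C_0\delta\ell}$.

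{\bf Step 3}. {\it Return to a unit ball.}
Theorem \ref{thm:H} gives $|\hat u|_1\ge e^{-H^2b}\int_{Q_b(X_2)}|\hat u|_1$ on $Q_b(X_3)$. Put $T=H+\ell a_0+Hb$. Since $b\ge2$, the ball $Q_b(X_3)$ contains $Q_1(X+T(1,v))$ whenever $|v-v_0|\le1/T$. Integrating over the latter ball and using \eqref{ell}, we get $m_*(X+T(1,v))\ge m_*(X)$.
\end{proof}

\subsection{Persistence}

\begin{proposition}[Persistence along rays]\label{prop:persist}
Let $V\subset\intr W$ be compact, and let $H$ be given by Theorem \ref{thm:H}. There is $c>0$ such that
\[
U(X+T'(1,v))\ge c\min\{1,m(X)\}\qquad\text{for all }X,\ v\in V,\ T'\ge H.
\]
\end{proposition}

\begin{proof}
By compactness, it suffices to treat those $v\in V$ with $|v-v_0|\le1/T$, where $v_0,T,L,\delta_0$ are as in Lemma \ref{lem:growth}. Put $X_j=X+jT(1,v)$ and $m_j=m(X_j)$. Fix an integer $\ell\ge HL/T$. By Theorem \ref{thm:H}, there is $h\in(0,1)$ such that
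\[
m_{j+1}\ge hm_j,\qquad m_{j+\ell}\ge h\int_{Q_L(X_j)}U .
\]
By Lemma \ref{lem:growth}, $m_{j+\ell}\le h\delta_0$ therefore implies $m_{j+1}\ge m_j$.

Let $\delta_1=\min\{m_0,h\delta_0\}$. Given $J\ge0$, let $j$ be the largest index in $[0,J]$ with $m_j\ge\delta_1$. If $j+\ell\le J$, then $m_{j+\ell}<\delta_1$, so $m_{j+1}\ge m_j$. This contradicts the choice of $j$. Hence $J-j<\ell$, and $m_J\ge h^\ell\delta_1$.

Finally, choose $J$ with $T'-JT\in[H,H+T)$. Theorem \ref{thm:H} gives $U(X+T'(1,v))\ge e^{-H(H+T)}m_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
If $c>c^*(e)$, there are $l>0$ and $s<cl$ with $\rho(s,le)\le1$. Increasing $s$ slightly makes $\rho<1$, and (a) follows from \eqref{crude}.

By (B2), $m(X_0)>0$ for some $X_0$. Let $V'\subset\intr W$ be a compact neighborhood of $V$. For large $t$, every point $(t,tv)$ with $v\in V$ has the form $X_0+T'(1,v')$ with $v'\in V'$ and $T'$ large. So (b) follows from Proposition \ref{prop:persist}.
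\end{proof}

\section{Asymptotic behavior at the front}\label{sec:front}
We now assume the hypotheses of Theorem \ref{thm:front}. Fix $e$ and use the variables \eqref{tilt}. Since $\Sigma>0$, there is a linear map $q\mapsto y\in\R^{N-1}$ such that, in the coordinates $(\lambda\cdot q,y)$,
\[
\tfrac12\Sigma:\nabla^2=\bar aD\Delta\qquad\text{for some }D>0.
\]
This change of coordinates, its inverse and $D^{\pm1}$ are bounded uniformly in $e$. Let $\tau$ be a translate of $t$, let $b\in\R$, and put
\[
z=\lambda\cdot q+r\log\tau-b,\qquad \eta=\frac{(z,y)}{\sqrt{D\tau}},\qquad \omega=(1+|\eta|^2)^{-(N+4)/2}.
\]
Primes will denote values at $(\tau-a,q-\zeta)$. If $\tau'=\tau-a\ge1$, then $\tau/\tau'\le1+a$, and so
\begin{equation}\label{parent}
|z'-z|+|y'-y|\le C|Y|,\qquad \omega'\le C(1+|Y|)^{N+4}\omega .
\end{equation}

The following barriers are constructed in Subsection \ref{sec:barriers}.

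\begin{lemma}\label{lem:barrier}
For each sufficiently small $\eps>0$ there are $K,\tau_0,c,C>0$ with the following property. For all $e$, $b$ and $\tau_1\ge\tau_0$, there are bounded functions $w^\pm(\tau,q)$ with values in $\R^n$, vanishing for $\tau<\tau_1/2$, such that
\begin{equation}\label{margin}
\pm(w^\pm-\cP w^\pm)\ge c\,\tau^{-r}(\tau^{-3/4}+e^{-\eps z})\,\omega\qquad\text{for }\tau\ge\tau_1,\ z\ge K.
\end{equation}
Moreover, the following hold for $\tau\ge\tau_1/2$.
\begin{enumerate}[(a)]
\item $w^+\ge\tau^{-r}\omega$, and $w^\pm\le C(1+z_+)\tau^{-r}\omega$.
\item $w^-\le0$ if $z\le K$ or $|\eta|\ge C\sqrt{\log\tau}$.
\item For each $L$ there is $C_L$ such that $w^-\ge\tau^{-r}z/C_L$ if $|\eta|\le L$ and $z,\tau\ge C_L$.
\end{enumerate}
\end{lemma}

The barrier $w^+$ decays in $y$, so boundedness of $u$ is not enough for a comparison on $\{z\le K\}$. The missing decay will come from neighboring directions.

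\begin{lemma}\label{lem:geom}
Let $\tau\ge t\ge0$, with $\tau$ large, and put $z_e=\lambda(e)\cdot x-s(e)t+r\log\tau$. Then, for each $e$,
\[
\max_{|\tilde e|=1}z_{\tilde e}\ \ge\ z_e+\frac{c|y|}{\sqrt\tau}-C\Big(1+\frac{|z_e|}{\sqrt\tau}\Big).
\]
\end{lemma}

\begin{proof}
For $N=1$ there is nothing to prove. Otherwise write $q=q_1e+q_2e^\perp$, where $q_2\ge0$ and $e^\perp$ is a unit vector orthogonal to $e$. Take $\tilde e=e\cos\phi+e^\perp\sin\phi$ with $\phi=\tau^{-1/2}$, and put $\tilde\lambda=\lambda(\tilde e)$. Then $|\tilde\lambda-\lambda|\le C\phi$ and $\tilde\lambda\cdot e^\perp\ge c\phi$. Since $\nabla\sigma(\lambda)=v$,
\[
z_{\tilde e}-z_e=(\tilde\lambda-\lambda)\cdot q-t\big[\sigma(\tilde\lambda)-\sigma(\lambda)-v\cdot(\tilde\lambda-\lambda)\big]\ge c\phi q_2-C\phi|q_1|-C.
\]
To conclude, use $|y|\le C(q_2+|q_1|)$ and $|q_1|\le C(|z_e|+\log\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:front}]
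We divide the proof into four steps.

{\bf Step 1}. {\it The upper bound {\rm(a)}.}
Apply Lemma \ref{lem:barrier} with any admissible $\eps$, with $b=0$ and with $\tau=t+\tau_1$, so that $z=z_e$. Fix $\tau_1$ so large that Lemma \ref{lem:geom} applies and its constant satisfies $C/\sqrt{\tau_1}\le1/2$. Constants in this step may depend on $K$ and $\tau_1$, but not on $T$. Define
\[
M_T=1+\sup\big\{e^{z_e/2}|u(t,x)|_1:\ 0\le t\le T,\ x\in\R^N,\ |e|=1\big\}.
\]
This is finite, by the boundedness of $u$ and by \eqref{crude} at the points $(s(e)+1,\lambda(e))$. The same estimate shows that $w$ is bounded on $\{t\le T\}$.

Fix $e$, and let $0\le t\le T$ and $z\le K$. By Lemma \ref{lem:geom},
\[
|u|_1\le CM_Te^{-3z/4}e^{-c|y|/\sqrt\tau}.
\]
Since also $|u|_1\le C$, it follows that
\[
e^z|u|_1\le Ce^{z/4}\min\{1,M_Te^{-c|y|/\sqrt\tau}\}\le C(1+\log M_T)^{N+4}\omega .
\]
Recall that $w_i=\psi_i^{-1}\tau^{-r}e^zu_i$. Hence $w\le M'w^+$ for $z\le K$, where $M'=C(1+\log M_T)^{N+4}$.

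For $z\ge K$ we have $w\le\tilde f+\cP w$, where $\tilde f_i=\psi_i^{-1}e^{\lambda\cdot q}f_i$. Applying (B2) at points near $(s,\lambda)$ gives
\[
|\tilde f|_1\le Ce^{-c(t+|q|)}\le C\tau^{-r-3/4}\omega .
\]
After enlarging the constant in $M'$, \eqref{margin} gives $M'w^+\ge\tilde f+M'\cP w^+$ in this region. Lemma \ref{lem:comp}, applied to $(w-M'w^+)_+$, yields $w\le M'w^+$ for $t\le T$. Therefore, for every $e$,
\begin{equation}\label{up}
|u|_1\le CM'(1+z_e)e^{-z_e}\qquad\text{for }z_e\ge0,\ 0\le t\le T.
\end{equation}
Inserting this in the definition of $M_T$, we find
\[
M_T\le C(1+\log M_T)^{N+4}.
\]
So $M_T$ is bounded independently of $T$. Since $\max_ez_e-Z$ is bounded, \eqref{up} and the boundedness of $u$ prove (a).

{\bf Step 2}. {\it The feedback ahead of the front.}
Put $\hat z=\lambda(e)\cdot x-s(e)t+r\log(1+t)$. By Step 1 and (A2), $|u|_1\le Ce^{-\kappa_1\hat z}$ for every $\kappa_1\in(0,1/2]$. The function $U$ obeys a bound of the same form. In the cumulative case this holds because $s(e)\ge c>0$ and
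\[
\hat z(t-a,x)\ge\hat z(t,x)+s(e)a-r\log(1+a),\qquad 0\le a\le t.
\]
The function $\hat z$ is Lipschitz on $\{t\ge0\}$. Taking $\kappa_1$ small, we get $E\le Ce^{-\kappa_1\hat z}$. Since $1-\theta_{ij}\le1$, the right-hand side of (A3) may be raised to any power in $(0,1)$. Hence, for every sufficiently small $\eps>0$,
\begin{equation}\label{loss}
1-\theta_{ij}(X;Y)\le Ce^{\eps_0|Y|/2}e^{-2\eps\hat z(X)}\qquad\text{where }\hat z(X)\ge0.
\end{equation}

{\bf Step 3}. {\it The lower bound {\rm(b)}.}
Apply Lemma \ref{lem:barrier} with such an $\eps$, with $\tau=t$ and with $b>0$. Then $\hat z\ge z+b$. Let $\cP_\theta$ be the operator $\cP$ with the factors $\theta_{ij}$ inserted, so that $w\ge\cP_\theta w$. By \eqref{loss}, \eqref{parent} and Lemma \ref{lem:barrier}(a), for $t\ge\tau_1$ and $z\ge K$,
\[
(\cP-\cP_\theta)(w^-)_+\le Ce^{-2\eps(z+b)}(1+z)\,t^{-r}\omega,
\]
where $C$ is independent of $b$ and $\tau_1$. Fix $b$ so large that this is at most the right-hand side of \eqref{margin}. Then
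\[
w^-\le\cP_\theta(w^-)_+\qquad\text{for }t\ge\tau_1,\ z\ge K.
\]

By Lemma \ref{lem:barrier}(b), $w^-$ can be positive only where $|q|\le C(b+\sqrt{t\log t})$. Recall that $v\in W$. So we can fix $\tau_1$ so large that these points, for $\tau_1/2\le t\le\tau_1$ and all $e$, lie in a compact subset of the region in (A2). There is then $\delta>0$, independent of $e$, such that $w\ge\delta w^-$ for $t\le\tau_1$.

The function $\varphi=(\delta w^--w)_+$ vanishes for $t\le\tau_1$ and for $z\le K$. Elsewhere,
\[
\delta w^--w\le\cP_\theta\big(\delta(w^-)_+-w\big)\le\cP\varphi .
\]
By Lemma \ref{lem:comp}, $w\ge\delta w^-$ everywhere.

Now let $C\le Z(t,x)\le\sqrt t$ with $C$ large, and let $e$ attain the maximum in the definition of $Z$. Then $z-Z$ is bounded. Lemma \ref{lem:geom} gives $|y|\le C_1\sqrt t$, with $C_1$ independent of $C$, so $|\eta|$ is bounded. By Lemma \ref{lem:barrier}(c),
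\[
u_i=\psi_it^re^{-z-b}w_i\ge c\,ze^{-z}\ge c\,Ze^{-Z}.
\]

{\bf Step 4}. {\it Persistence up to the front {\rm(c)}.}
Fix $v_0\in\intr W$, and let $H$ be the constant in Proposition \ref{prop:persist} for $V=\{v_0\}$. The function $Z$ is Lipschitz. By (b), for each large $Z_1$ there are $t_1,c>0$ such that $m\ge c$ on $\{Z=Z_1,\ t\ge t_1\}$. Choose $Z_1>Z_0$ so large that $Z$ varies by less than $Z_1-Z_0$ along every segment from $X$ to $X+H(1,v_0)$.

Let $Z(t,x)\le Z_0$ with $t$ large. Follow the ray $(t,x)-T'(1,v_0)$ for $0\le T'\le t-t_1$. If it meets $\{Z=Z_1\}$, it does so at some $T'\ge H$, and Proposition \ref{prop:persist} gives $U(t,x)\ge c$. Otherwise $Z(t_1,x-(t-t_1)v_0)<Z_1$. In that case $|x-tv_0|\le C$, and Theorem \ref{thm:speed}(b) applies. This completes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:barrier}}\label{sec:barriers}

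\begin{proof}
We choose $\eps$ first, then $K$, and then $\tau_0$. Until $K$ is fixed, constants do not depend on it. We always assume $\tau_0\ge2K^4$.

{\bf Step 1}. {\it The profiles.}
Put $h_0(\eta)=\eta_1e^{-|\eta|^2/4}$ and $h_1(\eta)=(1-e^{-\eta_1})\omega$, and define
\[
\mathcal Lh=-(r-\tfrac14)h-\tfrac12\eta\cdot\nabla h-\Delta h .
\]
The function $\tau^{-r+1/2}h_0(\eta)$ solves $(\partial_\tau-D\Delta)F=0$ in the variables $(\tau,z,y)$. Equivalently, $\mathcal Lh_0=-h_0/4$. Also,
\[
\frac{\mathcal Lh_1}{\omega}=(1-e^{-\eta_1})\frac{\mathcal L\omega}{\omega}+e^{-\eta_1}\Big(1-\frac{\eta_1}2+\frac{2(N+4)\eta_1}{1+|\eta|^2}\Big),
\]
and $\mathcal L\omega/\omega\to5/4$ as $|\eta|\to\infty$. The right-hand side equals $1$ when $\eta_1=0$. Since $\eta_1e^{-\eta_1}\le1-e^{-\eta_1}$, it is at least $1/2$ when $\eta_1\ge0$ and $|\eta|$ is large. So, within $\{\eta_1\ge0\}$, it is less than $1/4$ only on a compact subset of $\{\eta_1>0\}$, where $h_0>0$. Hence, for some $A>0$,
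\begin{equation}\label{Lpos}
\mathcal L(h_1-Ah_0)\ge\omega/4\qquad\text{for }\eta_1\ge0 .
\end{equation}

{\bf Step 2}. {\it Definition of $w^\pm$, and properties {\rm(a)--(c)}.}
The matrix with entries $\int e^{\eps\lambda\cdot\zeta}p_{ij}(dY)$ has spectral radius $\rho_\eps=\rho((1+\eps)s,(1+\eps)\lambda)$. By Lemma \ref{lem:disp}, $\sigma((1+\eps)\lambda)>(1+\eps)s$. So $\rho_\eps>1$ for small $\eps$, uniformly in $e$. Let $\phi$ be the normalized right Perron eigenvector, and set
\begin{gather*}
F^\pm=\tau^{-r+1/2}h_0\pm\tau^{-r+1/4}(h_1-Ah_0)\pm K^2\tau^{-r}\omega,\\
G_i^\pm=F^\pm+\mathcal T_iF^\pm,\qquad \Phi_i=\tau^{-r}e^{-\eps z}\omega\,\phi_i .
\end{gather*}
Here $\mathcal T_i$ acts in the variables $(\tau,q)$. For $\tau\ge\tau_1/2$, define
\[
w^\pm=G^\pm\mp\Phi\quad\text{if }z\ge0,\qquad w_i^+=\tau^{-r}\omega,\quad w^-_i=0\quad\text{if }z<0.
\]
For $\eta_1\ge-1$, the derivatives in $(\tau,q)$ of any fixed order satisfy
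\begin{equation}\label{der}
|\partial_\tau^j\nabla^lF^\pm|\le C\tau^{-r+1/2-j-l/2}\omega ,
\end{equation}
and $|h_0|+|h_1|\le C|\eta_1|\omega$. Consequently, for $z\ge0$,
\[
|w_i^\pm-F^\pm|\le C\tau^{-r}\omega,\qquad |F^\pm\mp K^2\tau^{-r}\omega|\le Cz\,\tau^{-r}\omega .
\]
Assume $A\tau^{-1/4}\le1$. Then $F^+\ge K^2\tau^{-r}\omega$ and $F^-\le\tau^{-r}(2\tau^{1/2}h_0-K^2\omega)$ for $z\ge0$. These bounds give (a) and (b) when $K$ is large. For $|\eta|\le L$ and $z\ge0$ we have $h_0\ge c_L\eta_1$ and $h_1\le\eta_1$. Thus $w^-\ge\tau^{-r}(c_Lz-C\tau^{-1/4}z-CK^2)$, which gives (c).

{\bf Step 3}. {\it The inequality \eqref{margin}.}
Let $\tau\ge\tau_1$ and $z\ge K$. Write $\cP=\cP_1+\cP_2$, according to whether $|Y|\le\tau^{1/4}$ or not. We have $|w^\pm|\le C\omega$ everywhere. By \eqref{parent} and the exponential moment of $Y$,
\begin{equation}\label{e1}
|\cP_2w^\pm|\le C\tau^{-r-1}\omega .
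\end{equation}

For $|Y|\le\tau^{1/4}$ we have $\tau'\ge\tau/2$, $\eta_1'\ge-1$ and $\omega'/\omega=1+O(\tau^{-1/4})$. Replace $F^\pm$ by its Taylor polynomial at $(\tau,q)$ of the form in Lemma \ref{lem:corr}. By \eqref{der}, this changes $G_j^\pm(\tau-a,q-\zeta)$ by at most $C(1+|Y|)^3\tau^{-r-1}\omega$. The contribution of $|Y|>\tau^{1/4}$ to the expectation of the polynomial is also $O(\tau^{-r-1}\omega)$. Lemma \ref{lem:corr} therefore gives
\[
G^\pm-\cP_1G^\pm=\bar a(\partial_\tau-D\Delta)F^\pm+O(\tau^{-r-1}\omega).
\]
The time derivative at fixed $q$ differs from the one at fixed $(z,y)$ by $r\tau^{-1}\partial_zF^\pm=O(\tau^{-r-1}\omega)$. By \eqref{Lpos},
\begin{equation}\label{e2}
\pm(G^\pm-\cP_1G^\pm)\ge\tfrac14\bar a\,\tau^{-r-3/4}\omega-CK^2\tau^{-r-1}\omega .
\end{equation}

Next, $\tau'^{-r}e^{-\eps z'}\ge\tau^{-r}e^{-\eps z}e^{\eps\lambda\cdot\zeta}$. So $\cP_1\Phi\ge(\rho_\eps-o(1))\Phi$ as $\tau\to\infty$, and for large $\tau$
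\begin{equation}\label{e3}
\cP_1\Phi-\Phi\ge c\,\tau^{-r}e^{-\eps z}\omega .
\end{equation}

Finally, $w^\pm$ differs from $G^\pm\mp\Phi$ only where $z'<0$. There $z+|z'|\le C|Y|$ by \eqref{parent}, and for $|Y|\le\tau^{1/4}$ the difference is at most $C(K^2+|z'|+e^{\eps|z'|})\tau^{-r}\omega$. If $\eps$ is small compared with $\eps_0$, it follows that
\begin{equation}\label{e4}
\big|\cP_1\big(w^\pm-(G^\pm\mp\Phi)\big)\big|\le CK^2e^{-2\eps z}\tau^{-r}\omega .
\end{equation}
Fix $K$ so large that, for $z\ge K$, this is at most half of the right-hand side of \eqref{e3}. Combining \eqref{e1}--\eqref{e4} and taking $\tau_0$ large proves \eqref{margin}.
\end{proof}

\subsection{Proof of Corollary \ref{cor}, and examples}\label{sec:examples}

\begin{proof}
Choose $\alpha>0$ so large that $A=P-\operatorname{diag}(d_i)+\alpha I$ satisfies $A_{ii}\ge1+\sup\mu_{ii}$ for all $i$. Let $\Gamma^i_a$ be the kernel of $e^{aD_i\Delta}$, which is a Dirac mass if $D_i=0$. Duhamel's formula is \eqref{model} with
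\[
f_i=e^{-\alpha t}\Gamma^i_t*u_i(0,\cdot),\qquad B_{ij}=e^{-\alpha a}\big(\delta_{ij}d_i\,\Gamma^i_a*J_i+A_{ij}\Gamma^i_a\big)(d\xi)\,da .
\]
The measure $\theta_{ij}B_{ij}$ is obtained by replacing $A_{ij}$ with $A_{ij}-\mu_{ij}(X-Y)$. Hence
\begin{equation}\label{thetamu}
0\le1-\theta_{ij}(X;Y)\le C(\nu*|u|_1)(X-Y).
\end{equation}
Testing with positive vectors shows that $\rho(s,le)\le1$ exactly when $s$ is at least the spectral bound in the statement. This gives (B1) and the formula for $c^*$. If $\widehat B(s,\lambda)$ is finite, then $s>D_i|\lambda|^2-\alpha$ for all $i$, which gives (B2).

Condition (F0) holds with $\ell_0=1$ and the diagonal matrix $B^0_{ii}=e^{-\alpha a}(d_i\Gamma^i_a*J_i+\Gamma^i_a)\,da$. We can take $k>0$ on a set $(0,\delta)\times\{|\xi|<\delta\}$, so $\cV=\R^N$. By \eqref{thetamu},
\[
\int_{Q_R(X)}\Theta_R\le C_R\int_{Q_{2R+L}(X)}|u|_1+C_R\|u\|_\infty\,\nu(\{|Y|>L\}),
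\]
which gives (F2).

Now assume the moment conditions. The spectral bound is positive at $l=0$ and grows superlinearly in $l$, so (A1) holds. Condition (A3) follows from \eqref{thetamu}, with $\gamma=1$ and small $\kappa$. A component with nonzero initial data is positive for $t>0$, because $u_i\ge f_i+B^0_{ii}*u_i$. Positivity passes to all components, because $P$ is irreducible and $P_{ij}-\mu_{ij}>0$ whenever $i\ne j$ and $P_{ij}>0$. Since $u$ is continuous, (A2) follows.
\end{proof}

\begin{remark}[The doubly nonlocal Fisher--KPP equation]
Consider
\[
\partial_tu=\kappa^+a^+*u-m_0u-\kappa^-u\,(a^-*u),\qquad \kappa^+>m_0>0,\quad\kappa^->0,
\]
where $a^\pm$ are probability densities that are continuous and positive at $0$, and $a^+\le C(1+|x|)^{-N-1}$. This is \eqref{system} with $n=1$ and $\mu=\kappa^-a^-*u$, so only boundedness needs checking. Take a cube $I$ with $a^-\ge c$ on $I-I$, and let $M=\sup_{t\le T,\,x}\int_{x+I}u$. Then $a^+*u\le CM$, and $y(t)=\int_{x+I}u$ satisfies $y'\le CM-cy^2$. Hence $M$ is bounded independently of $T$, and $\partial_tu\le C-m_0u$. Corollary \ref{cor} therefore applies without the condition $\kappa^+a^+\ge(\kappa^+-m_0)a^-$ of \cite{FKT}.
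\end{remark}

\begin{remark}[The network epidemic model of \cite{CW}]
Consider
\begin{align*}
\partial_tS&=d_0(J*S-S)+\delta(S_0-S)-S\textstyle\sum_{i,j}g_{ij}(u_j),\qquad S(0,\cdot)=S_0,\\
\partial_tu_i&=d_i(J*u_i-u_i)+\textstyle\sum_j\big(Sg_{ij}(u_j)+m_{ij}u_j\big),
\end{align*}
with positive constants $d_0,d_i,\delta,S_0$. Let $J$ be continuous and positive at $0$, with all exponential moments. Let the $g_{ij}$ be $C^2$, bounded, concave and nondecreasing, with $g_{ij}(0)=0$. Let $(m_{ij})$ be essentially nonnegative with negative spectral bound, and let $P=(S_0g_{ij}'(0)+m_{ij})$ be irreducible with $\Lambda_1(P)>0$.

Then $0<S\le S_0$, and $u$ lies below a constant supersolution. The losses $\mu_{ij}=S_0g_{ij}'(0)-Sg_{ij}(u_j)/u_j$ satisfy $0\le\mu_{ij}\le C(S_0-S+u_j)$. By Duhamel's formula, $S_0-S\le C\nu_0*|u|_1$, where $\nu_0$ is the space-time kernel of the semigroup generated by $d_0(J*\cdot-1)-\delta$. This kernel has an exponential moment. Hence both parts of Corollary \ref{cor} apply.
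\end{remark}

\end{document}
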